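# Sparsifying Many Steps at Once: Deterministic MIS and Maximal Matching in Low-Space MPC

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the low-space model of Massively Parallel Computation (MPC), an $n$-node graph is spread over machines with $O(n^\varepsilon)$ words each. Czumaj, Davies and Parter showed that a maximal independent set (MIS) and a maximal matching can be found deterministically in $O(\log\Delta+\log\log n)$ rounds, where $\Delta$ is the maximum degree. We improve this to $O(\sqrt{\log\Delta}+\log\log n)$ rounds. In the worst case this is also a factor $\log\log n$ below the best known randomized bound.

The total space is $O(n^{1+\varepsilon})$ when $\Delta\le n^\delta$ for a constant $\delta>0$, and polynomial for larger $\Delta$. Our main tool is a deterministic sparsification that remains valid for $\Theta(\sqrt{\log\Delta})$ consecutive steps of an MIS process.

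## 1 Introduction

The MPC model of Karloff et al. [KSV10] is the standard abstraction of systems such as MapReduce. It can simulate classical parallel algorithms, for example Luby's MIS algorithm [Lub86], and a central question is how much faster it can be. For MIS and maximal matching with sublinear local space, randomized algorithms have run in $o(\log n)$ rounds since 2018. This paper shows that randomness is not needed for that speed-up.

**The MPC model.** The input graph has $n$ nodes, $m$ edges and maximum degree $\Delta\ge2$. Its edges are distributed arbitrarily among machines with $O(n^\varepsilon)$ words of local space, for a constant $\varepsilon>0$. In a round, each machine computes within its space, with no bound on time, and then sends and receives $O(n^\varepsilon)$ words. The *total space* is the sum of the local spaces.

**Known bounds.** Ghaffari and Uitto [GU19] gave randomized algorithms for both problems with $O(\sqrt{\log\Delta}\,\log\log\Delta+\sqrt{\log\log n})$ rounds. This is still the best bound for general graphs (see [GG26]).

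The best deterministic bound for general graphs is $O(\log\Delta+\log\log n)$ rounds with $O(m+n^{1+\varepsilon})$ total space, due to Czumaj, Davies and Parter [CDP19]. Fischer, Giliberti and Grunau [FGG23] replaced $\Delta$ in this bound by the arboricity. For $\Delta=2^{\log^{o(1)}n}$, the paper [CDP21] obtains $O(\log\log\Delta+\log\log\log n)$ rounds using heavy local computation. It also derandomizes all MPC algorithms non-uniformly, with polynomially more machines. To our knowledge, no uniform deterministic algorithm with $o(\log n)$ rounds was known, even for $\Delta=n^\delta$ and polynomial total space.

### 1.1 New results

**Theorem 1 (MIS and maximal matching).** *For every constant $\varepsilon>0$ there are a constant $\delta>0$ and uniform deterministic MPC algorithms that find an MIS and a maximal matching in*
$$O\big(\sqrt{\log\Delta}+\log\log n\big)$$
*rounds with $O(n^\varepsilon)$ space per machine. The total space is $O(n^{1+\varepsilon})$ if $\Delta\le n^\delta$, and $n^{O(1)}$ for all $\Delta$.*

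For $\Delta\le n^\delta$ this improves the main theorem of [CDP19] within the same space bounds. For all graphs it gives $O(\sqrt{\log n})$ rounds. For $\log\Delta\le\log^{2/3}n$, Section 5.4 gives the smaller bound $O(\log^2\Delta/\log n+\log\log n)$.

The theorem has two limitations. For $\Delta>n^\delta$ we do not reach total space $O(m+n^{1+\varepsilon})$. Also, as in [CDP21], each machine runs an exhaustive search that fits in its space but takes exponential time.

#### 1.1.1 Our approach: one sample for many steps

A randomized algorithm can simulate $T\approx\sqrt{\log\Delta}$ steps at once because the nodes that may be marked in these steps form a sparse sample. A deterministic algorithm must choose this sample before it knows which nodes the early steps will delete. A fresh seed for every step costs $\Omega(T\log\Delta)$ bits, while only $O(\log n)$ bits can be searched in $O(1)$ rounds. If one seed is reused, the early steps might delete exactly the nodes sampled for the later ones.

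We sample in two stages, and the first stage oversamples. We show that this stage needs to fool only tests of size about $\Delta^{O(1)}2^{O(T^2)}$, although the outcome at a node depends on $\Delta^{\Theta(T)}$ nodes.

To prove this, we evaluate the process by depth-first search and replace its random probes one at a time. Parts of the search that are far from a probe see its outcome only through $O(T)$ bits on the stack, so small tables can replace them. The first stage leaves a sparse graph, on which the second stage can be derandomized directly.

#### 1.1.2 Implications to sparse graphs

Theorem 1.1 of [FGG23] gives a deterministic $O(\log\log n)$-round algorithm with linear total space for graphs of arboricity $\alpha$. It finds an independent set, or a matching, whose removal leaves maximum degree $\alpha^{O(1)}$. Applying Theorem 1 to the remaining graph gives the following.

**Corollary 2.** *MIS and maximal matching can be solved deterministically in $O(\sqrt{\log\alpha}+\log\log n)$ low-space MPC rounds. The total space is $O(m+n^{1+\varepsilon})$ if $\alpha\le n^{\delta'}$, for a constant $\delta'>0$, and polynomial otherwise.*

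**Comparison with earlier work.** In [CDP19], each sparsification serves a single step of Luby's algorithm. The generator of [CDP21] fools an entire neighborhood, which must therefore fit on a machine. Our new ingredient is Lemma 8, which avoids both restrictions.

The other ingredients adapt known ideas.

- Our process is a variant of Ghaffari's [Gha16], with the stalling of [Gha17, GU19] and a form of the sleeping rule of [Gha22].
- Its recursive evaluation is in the style of [NO08].
- Finding a generator by exhaustive search follows [CDP21].
- Counting scattered connected sets is the shattering method of [Bec91, BEPS16].
- Pipelining was used for sparse graphs in [GGJ20, FGG23].

## 2 Preliminaries

Logarithms are to base 2, and $n$ is assumed large. We write $N[v]$ and $N[A]$ for closed neighborhoods, and $p(A)=\sum_{x\in A}p(x)$.

A maximal matching is an MIS of the line graph. That graph has at most $n\Delta$ nodes and degree below $2\Delta$, and can be built in $O(1)$ rounds with $O(n\Delta^2)$ total space. After adjusting $\varepsilon$ and $\delta$, it therefore suffices to prove Theorem 1 for MIS.

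### 2.1 Communication in low-space MPC

**Lemma 3 ([GSZ11]).** *Sorting and prefix sums of $n^{O(1)}$ numbers take $O(1)$ deterministic rounds, with $O(n^\varepsilon)$ local space and linear total space.*

Thus in $O(1)$ rounds we can copy records, sum them by key and find minima. We can also double the radius of balls stored at the nodes, provided the square of the ball size fits on a machine. Many such tasks can run in parallel.

### 2.2 Concentration bounds

- **(C1)** A sum of independent indicators with mean at most $\mu$ is at least $6\mu$ with probability at most $2^{-6\mu}$ [MU05].
- **(C2)** A martingale with increments at most $a$ in absolute value and total conditional variance at most $v$ moves by $\gamma$ or more with probability at most $2\exp(-\gamma^2/(2v+2a\gamma/3))$ [Fre75].
- **(C3)** For even $t\ge4$, a sum of $K$ $t$-wise independent indicators differs from its mean by $\gamma$ or more with probability at most $2(tK/\gamma^2)^{t/2}$ [BR94].

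### 2.3 A generator for small tests

A *row* assigns a bit to each of $n^{O(1)}$ addresses. A *test of size $s$* is a list of at most $s$ addresses together with a program of at most $s$ bits. The program reads those addresses, uses at most $s$ bits of workspace, and accepts or rejects.

**Lemma 4.** *Let $s\ge\log n$ and $K\le n^{O(1)}$. There are $K$ rows such that, for every test of size $s$, the fraction of accepted rows is within $O(s/\sqrt K)$ of the acceptance probability of a truly random row. Any machine can compute any bit of these rows in space $s^{O(1)}$, without communication.*

*Proof.* There are at most $2^{t-2}$ tests, for some even $t=O(s^2)$. Draw the bits of all rows $st$-wise independently, using a random polynomial of degree less than $st$ over a binary field of size $n^{O(1)}$. The outcomes of a fixed test on the rows are then $t$-wise independent. By (C3) with $\gamma=2\sqrt{tK}$ and a union bound, some polynomial works for all tests.

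Every machine finds the first such polynomial by enumerating polynomials, tests, rows and test inputs. This takes space $s^{O(1)}$. ∎

**Roadmap.** Section 3 presents a randomized algorithm, and Section 4 proves the sparsification lemma. Section 5 proves Theorem 1 for small $\Delta$, and Section 6 treats large $\Delta$.

## 3 A randomized MIS algorithm

### 3.1 The process

The process runs for steps $t=0,\dots,T-1$ on a graph $H$. Each node $x$ has an initial *rate* $p_0(x)\le1$, which is a power of two.

An *item* is a pair $(x,t)$. It receives an independent uniform *label* $r(x,t)\in(0,1]$ and is *present* if $r(x,t)\le2^tp_0(x)$. This happens with probability $\pi(x,t)=\min\{1,2^tp_0(x)\}$. The items *of* a node set $Y$ are those with $x\in Y$.

Step $t$ is as follows.

1. The *height* $h(x,t)$ of a present item is the largest $j\le t$ with $r(x,t)\le2^{t-j}p_j(x)$. Node $x$ is *marked* if $h(x,t)=t$, that is, if $r(x,t)\le p_t(x)$.
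2. Let $W_t(x)=\sum4^{h(y,s)-t}$, summed over present items $(y,s)\ne(x,t)$ with $y\in N[x]$ and $s\le t$. Node $x$ is *quiet* if $W_t(x)<1$. It is *free* if no node of $N[x]$ joined in an earlier step, and *ready* if it is quiet and free.
3. Node $x$ *joins* if it is ready and marked. Set $p_{t+1}(x)=2p_t(x)$ if $x$ is ready, and $p_{t+1}(x)=p_t(x)/2$ otherwise.

A quiet node has no marked neighbor, so the joining nodes form an independent set. A ready node of rate 1 joins, so free nodes have rate at most 1. The threshold $2^{t-j}p_j(x)$ does not increase with $j$. Labels are compared only with $O(T)$ powers of two. In our application these are at least $n^{-O(1)}$, so $O(\log n)$ bits per item suffice.

A node set is *missed* if none of its nodes joins. Define
$$R(Y)=\sum_{y\in Y}p_0(y)\,\mathbf 1[\,Y\cup N[y]\text{ is missed}\,].$$

**Lemma 5.** *Suppose $p_0(N[x])\le1$ for all $x$. Let $Y_1,\dots,Y_k$ satisfy $p_0(Y_j)\le1$, and let the sets $N[N[Y_j]]$ be pairwise disjoint. Then $\mathbf E\prod_jR(Y_j)\le(5\cdot2^{-T/100})^k$.*

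*Proof.* Condition on the labels of all steps before $t$. For a set $Y$, let $\mathcal E$ be the event that some node of $Y$ joins in step $t$.

Fix $y\in Y$ and all labels of step $t$ except $r(y,t)$. Whether $y$ is ready does not depend on $r(y,t)$. Suppose that for some value of $r(y,t)$ the node $y$ is ready and $\mathcal E$ fails. Lowering this label to at most $p_t(y)$ makes $y$ join, and it can only increase $W_t$ at other nodes. So $y$ becomes the only node of $Y$ to join. Hence
$$p_t(y)\Pr[y\text{ ready},\neg\mathcal E]\le\Pr[y\text{ is the only node of }Y\text{ to join}].$$
The events on the right are disjoint for different $y$. Since $p_{t+1}(y)=\frac12p_t(y)+\frac32p_t(y)\mathbf 1[y\text{ ready}]$, summing gives
$$\mathbf E[\mathbf 1_{\neg\mathcal E}\,p_{t+1}(Y)]\le\tfrac12p_t(Y)+\tfrac32\Pr[\mathcal E].\tag{1}$$
Therefore $A_t=\mathbf 1[\text{no node of }Y\text{ joined before step }t]\,(p_t(Y)+2)$ is a supermartingale.

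Next fix a node $x$, and let $\mathcal E$ refer to the set $N[x]$. Put $d_t=p_t(N[x])$ and $e_t=d_t+e_{t-1}/2$. Let $V_t$ be the sum defining $W_t(x)$ with the item $(x,t)$ included, and let $e_{-1}=V_{-1}=0$.

An item $(y,t)$ has height $j$ with probability at most $2^{t-j}p_j(y)$. So
$$\mathbf EV_t\le V_{t-1}/4+\sum_{j\le t}2^{j-t}d_j=V_{t-1}/4+e_t.$$
Put $\Lambda_t=12d_t+2e_{t-1}+V_{t-1}$. This bound and (1) give
$$\Pr[x\text{ not quiet}]\le\mathbf EV_t\le\tfrac14\Lambda_t,\qquad\mathbf E[\mathbf 1_{\neg\mathcal E}\Lambda_{t+1}]\le\tfrac34\Lambda_t+18\Pr[\mathcal E].$$

Let $b_t$ count the steps before $t$ in which $x$ was not quiet. With $\lambda=33/32$, define
$$\Theta_t(x)=\mathbf 1[x\text{ free at step }t]\,\lambda^{b_t}(\Lambda_t+20).$$
If $x$ is free at step $t$, then
$$\lambda^{-b_t}\mathbf E\Theta_{t+1}(x)\le\lambda\big(\tfrac34\Lambda_t+18\Pr[\mathcal E]\big)+20(1-\Pr[\mathcal E])+20(\lambda-1)\tfrac14\Lambda_t\le\Lambda_t+20.$$
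Thus $\Theta_t(x)$ is a supermartingale, and $\Theta_0(x)\le32$.

If $N[y]$ is missed, then $p_T(y)=2^{T-2b_T}p_0(y)$, where $b_T$ refers to $y$. So either $p_0(y)\le2^{-T/2}p_T(y)$, or $\Theta_T(y)\ge20\lambda^{T/4}$. It follows that $R(Y)\le M_T(Y)$, where
$$M_t(Y)=2^{-T/2}A_t+\tfrac1{20}\lambda^{-T/4}\sum_{y\in Y}p_0(y)\Theta_t(y).$$
This is a nonnegative supermartingale with $M_0(Y)\le5\cdot2^{-T/100}$.

Given the past, $M_{t+1}(Y)$ depends only on step-$t$ labels in $N[N[Y]]$. The variables $M_{t+1}(Y_j)$ are therefore conditionally independent, and $\prod_jM_t(Y_j)$ is a supermartingale. ∎

### 3.2 Evaluating the process by depth-first search

The *value* of a present item $(x,t)$ is its height together with whether $x$ joins in step $t$. Two procedures compute values.

**Scan$(x,t)$** goes through the present items counted in $W_t(x)$ in lexicographic order and calls Eval on each. It stops as soon as the partial sum reaches 1. If this never happens, $x$ is quiet, and the values show whether $x$ is free. In either case the scan decides whether $x$ is ready.

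**Eval$(y,s)$** runs Scan$(y,j)$ for $j=0,\dots,s-1$ in turn, obtaining $p_{j+1}(y)$. As soon as $r(y,s)>2^{s-j-1}p_{j+1}(y)$, it returns height $j$ and "no". If this never happens, $y$ is marked, and there are two cases.

- An ordinary call runs Scan$(y,s)$, *flags* that scan's calls to items of step $s$, and returns height $s$ and whether $y$ is ready.
- A flagged call returns height $s$ and "no" at once. This is correct because its caller is a marked neighbor.

**Lemma 6.** *(i) Every chain of nested calls to Eval has at most $2T$ items. They are distinct, and their heights do not increase along the chain. (ii) One call causes at most $11^T$ calls, including itself.*

*Proof.* (i) Eval$(y,s)$ runs Scan$(y,j)$ only if $h(y,s)\ge j$, and that scan calls items of step at most $j$. So heights do not increase. The step decreases at every nested call except a flagged one. A flagged call goes to a different node and makes no flagged call itself.

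(ii) We show by induction that Scan$(x,0),\dots,$ Scan$(x,t-1)$ together cause at most $11^t-1$ calls. Flags can only lower this cost.

Consider Scan$(x,t)$. A call to an item of height $h<t$ runs only scans $0,\dots,h$, so it costs at most $11^{h+1}\le11^t4^{h+1-t}$. The called items other than the last satisfy $\sum4^{h-t}<1$, so together they cost at most $4\cdot11^t$.

The last call costs at most $11^t$ if it is flagged or its item has height below $t$. Hence a flagging scan costs at most $5\cdot11^t$. In the remaining case the last call costs $11^t$ plus one flagging scan. So Scan$(x,t)$ costs at most $10\cdot11^t$, which completes the induction. ∎

### 3.3 Phases

Let $\beta\ge2^{10}$ be a power of 4. Put $T=250\log\beta$ and $\xi=1/(2\beta^2)$, so that $5\cdot2^{-T/100}\le\xi$.

Every node of the current graph has a *weight* $w(v)$ and a *pressure* $P(v)\ge w(N[v])$. Initially $w(v)$ is the largest power of 4 that is at most $1/(\Delta+1)$, and $P(v)=1$. A *phase* does the following.

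1. The nodes with $P(v)\le\beta$ are the *candidates*. Run the process on the graph $H$ that they induce, with $p_0=w/\beta$.
2. Output the nodes that join. Delete them and their neighbors.
3. Set $w'=\beta w$ for candidates and $w'=w/\beta$ for all other nodes. Set $P'(v)=\max\{w'(N[v]),P(v)/\beta\}$ in the new graph.

The hypothesis $p_0(N_H[x])\le1$ of Lemma 5 holds by the choice of candidates.

The *potential* of a node is $\Phi(v)=w(v)^{-1/2}(1+P(v))$, and it is 0 once $v$ is removed. It starts at no more than $4\Delta$. It is at least 1 while $v$ remains, because $P(v)\ge w(v)$. Write $\Phi(U)=\prod_{v\in U}\Phi(v)$, and $\Phi'$ for the potential after the phase.

For the analysis, partition the candidates in each $N[v]$ into *groups* $Y$ with $p_0(Y)\le1$. After merging pairs of groups whose rates each sum to at most $1/2$, there are at most $1+2P(v)/\beta$ groups. Let $\mathcal Y$ consist of all groups and all sets $N_H[x]$.

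Fix an integer $k\ge1$. A *query* is a collection of at most $2k$ members of $\mathcal Y$. It *holds* if all of them are missed. It is a query *of $U$* if its sets lie within distance 2 of $U$.

**Lemma 7.** *Let $U$ consist of $k$ nodes at pairwise distance at least 7. Suppose the phase outputs a random independent set of candidates, under which each query of $U$ holds with probability at most $\xi^k$ larger than under the process. Then $\mathbf E\Phi'(U)\le\beta^{-k/4}\Phi(U)$.*

*Proof.* If $v$ survives, all its groups are missed, and the surviving candidates in $N[v]$ have new weight at most $\beta^2\sum_YR(Y)$ in total. Here $Y$ ranges over the groups of $v$. Hence
$$\Phi'(v)\le w'(v)^{-1/2}\Big(1+P(v)/\beta+\beta^2\sum_YR(Y)\Big).$$

Multiply over $v\in U$ and expand. Each random term contains a product $\prod_{v\in A}R(Y_v)$ with $\emptyset\ne A\subseteq U$. This product is a nonnegative combination of indicators of queries of $U$, with coefficients summing to at most 1. By Lemma 5, its expectation is at most $\xi^{|A|}+\xi^k\le\beta^{-2|A|}$. Therefore
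$$\mathbf E\Phi'(U)\le\prod_{v\in U}w'(v)^{-1/2}\big(2+3P(v)/\beta\big).$$
For a candidate the factor is at most $5\beta^{-1/2}w(v)^{-1/2}$. For any other node it is at most $5\beta^{-1/2}w(v)^{-1/2}P(v)$. Both are at most $\beta^{-1/4}\Phi(v)$. ∎

## 4 Deterministic sparsification of the process

We state the main lemma in a slightly more general setting, which Section 6 needs.

Let $H$ have maximum degree at most $\Delta_0$. Let $\mathcal Y$ be a family of sets of at most $\Delta_0+1$ nodes that contains every $N[x]$, with each node in at most $2\Delta_0+2$ sets.

Items are present independently with probabilities $\pi(i)$, each zero or a power of two at least $n^{-O(1)}$. A present item has the same conditional label distribution as before. The process and Lemma 6 do not depend on the choice of $\pi$. Write $\Pr_\pi[\mathcal Q]$ for the probability that query $\mathcal Q$ holds. Assume that the *load* $\pi(Y)$, summed over the items of $Y$, is at most $L$ for all $Y\in\mathcal Y$, where $L\ge\log^2n$.

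Each item also has a *sampling rate* $\sigma(i)$, a power of two at least $n^{-O(1)}$, satisfying
$$\sigma(i)=1\quad\text{or}\quad\pi(i)\le\sigma(i)/D.\tag{2}$$
Here $D$ is the oversampling factor, chosen in Lemma 8.

A row $X$ reserves $O(\log n)$ addresses for each item. We read their bits as a binary fraction $u_X(i)$. The *sample* is $S_X=\{i:u_X(i)<\sigma(i)\}$. Put $\pi_X(i)=\pi(i)/\sigma(i)$ on $S_X$ and $\pi_X(i)=0$ elsewhere. Let $H_X$ be the subgraph induced by the nodes that have an item in $S_X$.

**Lemma 8 (Sparsification).** *Let $n^{-O(1)}\le\eta<1$ and $\theta=2^TkL/\eta$. There are a power of two $D=\theta^{O(1)}$ with $D\ge\theta$, and a size $s=(\Delta_0L^T\theta)^{O(1)}$, for which the $K$ rows of Lemma 4 have the following property.*

*For each $Y\in\mathcal Y$, at most an $s^2/\sqrt K$ fraction of the rows are designated bad for $Y$. Suppose $X$ is not bad for any set of a query $\mathcal Q$, nor for any $N[x]$ with $x$ at distance at most $2T$ in $H_X$ from a node of $\bigcup\mathcal Q$. Then*
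$$\big|\Pr\nolimits_{\pi_X}[\mathcal Q]-\Pr\nolimits_\pi[\mathcal Q]\big|\le\eta.$$
*The exponents in $D$ and $s$ are absolute constants.*

### 4.1 Replacing one probe at a time

Consider the following *exploration*. For each set of $\mathcal Q$, go through its items in order and call Eval on the first $12L$ present ones. Output 1 if none of these items joins. Remember every computed value, and never evaluate an item twice.

If the sets of $\mathcal Q$ have load at most $2L$, then by (C1) the output is the indicator of $\mathcal Q$, except with probability $n^{-\omega(1)}$.

Items are revealed only when needed. A *probe* asks for the next present item in the list being scanned. It reveals that item, its label, and the absence of the items skipped. Each list consists of items of one set $Y\in\mathcal Y$, and we say that the probe is *in $Y$*.

By Lemma 6 there are at most $q=O(kLT11^T)=\theta^{O(1)}$ probes. An item found present is called immediately. Hence, before every probe,

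$(*)$ *each item known to be present is either on the stack or finished, with its value known.*

In *hybrid $j$*, items revealed by the first $j$ probes follow $\pi_X$, and all others follow $\pi$. Hybrids $0$ and $q$ are the two explorations that we want to compare.

Let $b$ be the transcript of the first $j-1$ probes. It has the same distribution in hybrids $j-1$ and $j$. It determines the ordered list of unrevealed items that probe $j$ may reveal. The *outcome* $o$ of that probe is the first present item of this list with its label, or "none".

Let $\omega$ be an independent configuration of all items, drawn from $\pi$. Let $F(b,\omega,o)$ be the output when all items still unrevealed after $o$ are taken from $\omega$. The output probabilities of hybrids $j$ and $j-1$ differ by $\mathbf E_b\mathbf E_\omega\Gamma(b,\omega,X)$, where
$$\Gamma(b,\omega,X)=\sum_o\big(\Pr\nolimits_{\pi_X}[o\mid b]-\Pr\nolimits_\pi[o\mid b]\big)F(b,\omega,o).\tag{3}$$

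Call $\omega$ *regular* if every set of $\mathcal Y$ has at most $12L$ items present in $\omega$. By (C1) this fails with probability $n^{-\omega(1)}$.

### 4.2 A short description of the rest of the exploration

**Lemma 9.** *Fix $Y\in\mathcal Y$ and a regular $\omega$. There is a program of size and workspace $(\Delta_0L^T\theta)^{O(1)}$ with the following property. For every query and every transcript $b$ whose next probe is in $Y$, some advice string of $M=\theta^{O(1)}$ bits makes the program compute the probe's list and the function $o\mapsto F(b,\omega,o)$.*

*Proof.* For a node set $A$, let $B(A)$ be the set of nodes reachable from $A$ by a path of at most $2T$ edges on which every node after the first has an item present in $\omega$. Regularity gives $|B(A)|\le|A|(12L+1)^{2T}$. Define
$$Z_1=N[B(N[Y])],\qquad Z_2=\bigcup\{Y'\in\mathcal Y:Y'\cap Z_1\ne\emptyset\},\qquad Z_3=N[B(Z_2)].$$
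The program stores the names and elements of all sets of $\mathcal Y$ that meet $Z_3$. It also stores $p_0,\pi,\sigma$ and $\omega$ on $Z_3$. This takes $(\Delta_0L^T\theta)^{O(1)}$ bits.

Let $i_1,\dots,i_\nu$ be the stack after $b$, outermost first. Given $o$, we can compute $F$ by a sequence of *runs*. We first rerun the calls to $i_\nu,\dots,i_1$, in this order and with their original flags. We then rerun the examination of each set of $\mathcal Q$.

During a run we look up the values of items finished in $b$ and of stack items already recomputed. By Lemma 6(i), no other stack item is requested. By $(*)$, every item on which a run recurses is either the item of $o$ or an item present in $\omega$. There are two kinds of runs.

*Near runs* are those for a stack item at a node of $Z_1$, or for a set of $\mathcal Q$ that meets $Z_1$. The item of $o$ lies at a node of $Y\subseteq Z_2$. So a near run recurses only at nodes of $B(Z_2)$ and inspects only items of $Z_3$. From $b$ and the stored sets, the program can tell which of these items have been revealed. It can therefore perform the run itself.

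*Far runs* are all the others. If $x\notin Z_1$, then $N[B(\{x\})]$ is disjoint from $Y$. Indeed, a path from $x$ to $N[Y]$ of the kind defining $B$ would, when reversed, place $x$ in $Z_1$. A far run starts at such nodes, so it never inspects an item of $Y$. For fixed $b$ and $\omega$, its result thus depends on $o$ only through the values of the stack items already recomputed.

By Lemma 6(i), the heights of those items form a monotone sequence of at most $2T$ numbers below $T$. Their values therefore have at most $2^{3T}\cdot2^{2T}=32^T$ possibilities. Each far run can be replaced by a table with $32^T$ entries.

The advice consists of $b$, the stack with its flags, the values of finished items, the names of the sets of $\mathcal Q$, and at most $2T+2k$ tables. Its length is $\theta^{O(1)}$. ∎

### 4.3 Completing the proof of Lemma 8

Let $\gamma=\eta/(3q)$. For each $Y$ and regular $\omega$, define a test on the bits reserved for the items of $Y$. It enumerates all $2^M$ advice strings for the program of Lemma 9, evaluates (3) for each, and accepts if all results are at most $\gamma$ in absolute value. For malformed advice the result is taken to be 0. This test has size $(\Delta_0L^T\theta)^{O(1)}$.

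Fix an advice string and let $X$ be a truly random row. Membership in $S_X$ is independent across items, and $\mathbf E\pi_X(i)=\pi(i)$. So (3) has mean zero.

Items with $\sigma(i)=1$ are always sampled. Changing the membership of any other item changes (3) by at most $\pi(i)/\sigma(i)\le1/D$. The Doob martingale of (3) thus has increments at most $1/D$. Its total conditional variance is at most $\sum_i\sigma(i)(\pi(i)/\sigma(i))^2\le L/D$, where the sum is over items of $Y$ with $\sigma(i)<1$. By (C2),
$$\Pr[|\Gamma|>\gamma]\le2\exp\big(-\gamma^2D/(3L)\big)\le2^{-M-\log^2n}$$
for a suitable $D=\theta^{O(1)}$. So a truly random row is rejected with probability $n^{-\omega(1)}$. The same martingale bound applies to a second test, which checks that $\pi_X(Y)\le2L$.

Call a generator row $X$ *bad for $Y$* if either of the following holds:

- $\pi_X(Y)>2L$;
- with probability more than $\gamma$ over $\omega$, either $\omega$ is irregular or the test for $(Y,\omega)$ rejects $X$.

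By Lemma 4 and Markov's inequality, the fraction of bad rows is $O(s/(\gamma\sqrt K))$. This is at most $s^2/\sqrt K$ after enlarging $s$.

Now let $X$ satisfy the hypothesis of Lemma 8. Every present item in $b$ belongs to $S_X$. By Lemma 6(i), the next probe is therefore in a set for which $X$ is not bad. Since $|\Gamma|\le1$, we get $|\mathbf E_\omega\Gamma|\le2\gamma$ for every $b$. Summing over the $q$ probes and adding the truncation errors gives $2\eta/3+n^{-\omega(1)}\le\eta$. ∎

## 5 MIS in $O(\sqrt{\log\Delta}+\log\log n)$ rounds with $O(n^{1+\varepsilon})$ total space

Let $c>0$ be a small constant and assume $\Delta\le n^c$. In expressions $n^{O(c)}$, the hidden constant is absolute. Set
$$k=\Big\lceil\frac{c\log n}{\log\Delta}\Big\rceil,\qquad\log\beta=2\big\lceil\sqrt{\log\Delta}\,\big\rceil+8,\qquad L=2^T\log^4n,\qquad\eta=\frac{\xi^k}{\log n}.$$
The sets $\mathcal Y$ of Section 3.3 have load below $2^T$, so Lemma 8 applies with $\Delta_0=\Delta$. Take $D$ and $s$ from that lemma, and put $\sigma(i)=\min\{1,D\pi(i)\}$.

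We have $\log D=O(Tk+\log\log n)$ and $T^2k=O(c\log n)$. Hence
$$\Delta^k,\quad D^T,\quad s\quad\text{are all }n^{O(c)}.\tag{4}$$

The algorithm works in *sweeps*. A sweep starts with the graph $G_0$ induced by the $n_0$ undecided nodes. A *tuple* is a set of $k$ nodes that are at pairwise distance at least 7 in $G_0$ and form a connected set in the power graph $G_0^7$. Each node lies in at most $(2e\Delta^7)^k=\Delta^{O(k)}$ tuples. Let $\Psi=\sum_U\Phi(U)$, summed over all tuples.

> **Algorithm 1: outline of a sweep**
> 1. Collect the balls of radius $7k$ in $G_0$, list the tuples, and initialize $w$ and $P$.
> 2. Perform $J=O(\sqrt{\log\Delta})$ phases. In each, try all generator rows, choose good ones, and *defer* a few nodes by removing them until the next sweep.
> 3. Solve each remaining component on one machine.

### 5.1 Collecting the sampled graphs in advance

A phase needs balls of radius $2T$ in $H_X$ for every row $X$. Collecting them from scratch would take $g=\lceil\log2T\rceil$ doubling steps, so we start $g$ phases early. Before the first phase we insert $g$ idle phases, in which the state does not change.

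Fix a target phase and a row $X$. At the time $j$ phases before the target, where $0\le j\le g$, call a node $x$ a *$j$-prospect* if
$$P(x)\le\beta^{j+1}\quad\text{and}\quad u_X(x,t)<D2^T\beta^jw(x)\ \text{ for some }t.$$
In one phase, $w$ grows and $P$ falls by a factor of at most $\beta$. So every $(j-1)$-prospect is a $j$-prospect. Every node of $H_X$ is a 0-prospect.

A $j$-prospect is *crowded* if more than $\kappa_j=D^2\beta^{2j+1}$ of its neighbors are $j$-prospects. For a truly random row, a node with $P(x)\le\beta^{j+1}$ has at most $TD2^T\beta^{2j+1}\le\kappa_j/6$ such neighbors in expectation. By (C1) and Lemma 4, it is crowded for an $O(s/\sqrt K)$ fraction of the rows.

At time $j$ we discard the crowded $j$-prospects, for this row and target only. Let $\Gamma_j$ be the graph induced by the $j$-prospects not discarded so far. We maintain the balls of radius $2^{g-j}$ in $\Gamma_j$.

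Since $\Gamma_{j-1}$ is an induced subgraph of $\Gamma_j$, one restriction and one doubling step produce the next balls. Their size is at most
$$(\kappa_j+1)^{2^{g-j}}=D^{O((j+1)2^{-j}T)}=D^{O(T)}=n^{O(c)}.$$
All rows and all pending targets are handled in parallel, in $O(1)$ rounds per phase.

### 5.2 Choosing the rows

A second generator from Lemma 4, with $K'$ rows $X'$, supplies the remaining bits. They decide which items of $S_X$ are present, with probabilities $\pi_X$, and give the labels. Items at discarded nodes are treated as absent.

For each pair $(X,X')$, every node of $\Gamma_0$ determines from its ball whether it joins, by Lemma 6(i). This is a run of the process, so the result is an independent set. Lemma 3 then gives $\Phi'(U)$ for every tuple and every pair in $O(1)$ rounds.

Call a tuple $U$ *slow for $X$* if the average of $\Phi'(U)$ over $X'$ exceeds $\beta^{-k/4}\Phi(U)$.

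**Lemma 10.** *For suitable $K,K'=n^{O(c)}$, some row $X$ has at most $n_0n^{-2c}/k$ slow tuples.*

*Proof.* Call a node *spoiled* if it was crowded during the preparation of this phase, or lies in a set for which $X$ is bad. Averaged over $X$, there are at most $n_0n^{O(c)}/\sqrt K$ spoiled nodes.

Let $A_U$ be the set of nodes within distance 2 of a tuple $U$. Call $U$ *clean* if no spoiled node lies in $A_U$, or within distance $2T$ in $H_X$ of a node of $A_U$.

Let $U$ be clean and let $\mathcal Q$ be a query of $U$. Lemma 8 applies to $\mathcal Q$, and no discarded node affects it. Whether $\mathcal Q$ holds depends on a part of $H_X$ with $n^{O(c)}$ nodes. So it is a test of size $n^{O(c)}$ on $X'$, and a suitable $K'=n^{O(c)}$ fools it with error $\eta$. The total error is $2\eta\le\xi^k$. By Lemma 7, $U$ is not slow.

If $U$ is not clean, take a shortest path in $H_X$ from $A_U$ to a spoiled node. (The path is trivial if $A_U$ contains a spoiled node.) Its other nodes are not spoiled, so each has at most $\kappa_0$ neighbors in $H_X$. Following such paths backwards, one spoiled node accounts for at most $\kappa_0^{O(T)}\Delta^{O(k)}=n^{O(c)}$ tuples, by (4).

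The average number of slow tuples is therefore at most $n_0n^{O(c)}/\sqrt K$. A large enough $K=n^{O(c)}$ proves the lemma. ∎

We choose the row $X$ with the fewest slow tuples. We then choose $X'$ to minimize the sum of $\Phi'(U)$ over the tuples that are not slow, and carry out the phase with this pair. Finally, we defer all surviving nodes of slow tuples. Removing them preserves $P(v)\ge w(N[v])$.

Thus each phase defers at most $n_0n^{-2c}$ nodes and reduces $\Psi$ by a factor of at least $\beta^{k/4}$.

### 5.3 Completing the proof of Theorem 1 for $\Delta\le n^c$

Initially $\Psi\le n\Delta^{O(k)}=\Delta^{O(k/c)}$. After $J=O(\log\Delta/(c\log\beta))=O(\sqrt{\log\Delta})$ phases we have $\Psi<1$, so no tuple survives intact. All weights stay between $n^{-O(1)}$ and $n^{O(1)}$, because $\beta^J=\Delta^{O(1/c)}$.

Let $C$ be a remaining component and let $v\in C$. Start from $\{v\}$. While some node of $C$ is at $G_0$-distance at least 7 from the chosen nodes, add one at distance exactly 7. Such a node exists because $C$ is connected. This must stop before $k$ nodes are chosen, since they would form a surviving tuple.

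Hence $C$ lies in the ball of radius $7k$ around $v$. After updating its ball, every node computes the lexicographically first MIS of its component.

The undecided nodes are now the deferred nodes with no neighbor in the output. There are at most $Jn_0n^{-2c}\le n_0n^{-c}$ of them, so $O(1/c)$ sweeps decide every node.

A sweep takes $O(\log k+g+J)=O(\sqrt{\log\Delta}+\log\log n)$ rounds. Every ball and every generator computation needs $n^{O(c)}$ space, and the total space is $KK'n^{1+O(c)}=n^{1+O(c)}$. Choosing $c$ small in terms of $\varepsilon$, and $\delta=c$, completes the proof. ∎

### 5.4 A smaller bound for low degrees

Suppose $\log\Delta\le\log^{2/3}n$. Keep $k$, but take $\log\beta=2\lceil c\min\{\log\Delta,\log n/\log\Delta\}\rceil+8$ and omit the first sampling stage.

Balls of radius $2T$ in $G_0$ now have $n^{O(c)}$ nodes, so we collect them once. Since $1/\eta=n^{O(c)}$, the second generator alone fools every query, and no tuple is slow. The argument of Section 5.3 then gives $O(\log^2\Delta/\log n+\log\log n)$ rounds within the same space bounds.

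## 6 MIS in $O(\sqrt{\log n})$ rounds for large degrees

Let $\Delta>n^c$. Take $k=1$ and $\log\beta=2\lceil\sqrt{c\log n}\,\rceil+8$. Define $L,\eta,D,\sigma$ as in Section 5, so again $D^T=n^{O(c)}$. We run $O(\log n/\log\beta)$ phases, so all weights and sampling rates are at least $n^{-O(1)}$.

The tests of Lemma 8 would now be too large, so we sample in several stages. Split the digits of $u(i)$ into $I=O(1)$ blocks of $a=\lceil c\log n\rceil$ digits. Take block $\ell$ from its own row $X_\ell$, and write $X=(X_1,\dots,X_I)$.

The condition $u_X(i)<\sigma(i)$ asks for a certain number of leading zeros in each block. Thus $\sigma(i)=\prod_\ell\sigma_\ell(i)$ with $\sigma_\ell(i)\ge2^{-a}$.

We take $s=n^{O(c)}$ from Lemma 8 with $\Delta_0=2^aDL$. We take $K=n^{O(1)}$ so large that $s^2/\sqrt K\le n^{-10}$.

**Lemma 11.** *Fill some of the blocks independently, each either with truly random bits or from a uniformly chosen generator row. Require all items of a set $A$ to have the same prescribed numbers of leading zeros in these blocks. Let $\rho$ be the probability that truly random bits meet this requirement. With probability at least $1-n^{-5}$, only $O(\rho|A|+\log^2n)$ items meet it.*

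*Proof.* Process the blocks in turn. If the current block has rate $\rho_\ell$, split the surviving items into chunks of at most $\lceil\log^2n/\rho_\ell\rceil$ items, all but one of them full.

By (C1) and Lemma 4, a chunk keeps more than $12\log^2n$ items with probability $O(n^{-10})$. If no chunk does, then $z$ survivors are reduced to at most $12(\rho_\ell z+\log^2n)$. There are $O(1)$ blocks and at most $nT$ chunks for each. ∎

**Lemma 12.** *For every query $\mathcal Q$, $\ \big|\mathbf E_X\Pr_{\pi_X}[\mathcal Q]-\Pr_\pi[\mathcal Q]\big|=O(\eta)$.*

*Proof.* If all blocks are truly random, the process runs with probabilities $\pi$. We replace the blocks by generator rows one at a time.

To replace block $\ell$, condition on all other blocks. Put $\pi'(i)=\pi(i)\sigma_\ell(i)/\sigma(i)$ if $i$ passes those blocks, and $\pi'(i)=0$ otherwise. Let $H'$ be induced by the nodes that have an item with $\pi'(i)>0$.

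If block $\ell$ is truly random, the process runs on $H'$ with probabilities $\pi'$. If it comes from a row $X_\ell$, the process runs with probabilities $\pi'_{X_\ell}$, defined by the rates $\sigma_\ell$. These rates satisfy (2) for $\pi'$.

Let $Y$ be a set $N_H[x]$ or a set of $\mathcal Q$. Split its items into $O(\log n)$ classes by the value of $\pi(i)$, and apply Lemma 11 to each class. With probability $1-O(1/n)$, all these sets satisfy
$$\pi'(Y)=O(\pi(Y)+\log^3n)\le L.$$
Every nonzero $\pi'(i)$ is at least $2^{-a}/D$, so each set then has at most $\Delta_0$ nodes in $H'$.

Lemma 8 now applies to $H'$ and these sets. With probability $1-O(1/n)$, the row $X_\ell$ is bad for none of them. So each of the $I$ replacements costs at most $\eta+O(1/n)=O(\eta)$. ∎

### 6.1 Completing the proof of Theorem 1

We run a single sweep in which the tuples are single nodes and nothing is deferred. We collect balls as in Section 5.1, for all $K^I$ choices of $X$, and try all pairs $(X,X')$ as in Section 5.2.

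Fix a query, and apply Lemma 11 to classes of items of equal weight and step. With probability $1-O(1/n)$ over $X$, two things hold:

- No node is crowded, since $O(TD2^T\beta^{2j+1}+T\log^3n)\le\kappa_j$.
- The sets of the query contain only $n^{O(c)}$ nodes of $H_X$.

For such $X$, the query is a test of size $n^{O(c)}$ on $X'$, which the second generator fools with error $\eta$. Together with Lemma 12, this shows that over a random pair $(X,X')$ every query has error $O(\eta)\le\xi$.

By Lemma 7, the pair that minimizes the new value of $\Psi=\sum_v\Phi(v)$ reduces it by a factor of at least $\beta^{1/4}$. Initially $\Psi\le4n^2$. After $O(\log n/\log\beta)=O(\sqrt{\log n})=O(\sqrt{\log\Delta})$ phases, no node remains.

Each phase takes $O(1)$ rounds, with sums over large neighborhoods computed by Lemma 3. The local space is $n^{O(c)}$, and the total space is $K^IK'n^{O(1)}=n^{O(1)}$. Together with Section 5.3 and the reduction in Section 2, this proves Theorem 1. ∎

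## 7 Conclusions

We have shown that one deterministically chosen sample can support $\Theta(\sqrt{\log\Delta})$ steps of an MIS process. This gives deterministic low-space MPC algorithms for MIS and maximal matching with $O(\sqrt{\log\Delta}+\log\log n)$ rounds.

Three questions remain open. Can the total space be reduced to $O(m+n^{1+\varepsilon})$ for $\Delta>n^\delta$? Can the local computation be made polynomial? Is $o(\sqrt{\log n})$ rounds possible? The last question is open even for randomized algorithms, and [ABGS25] gives a barrier for approaches based on non-adaptive local exploration.
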